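\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\Box$\medskip}
\def\tO{\widetilde O}
\def\hO{\widehat O}
\def\eps{\varepsilon}
\def\cD{{\cal D}}

\begin{document}

\title{Maximum Weight Matching in Time $n^{1/3+o(1)}\,m\log W$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a Las Vegas algorithm that finds a maximum weight matching, or a minimum weight perfect matching, of a general graph in expected time $n^{1/3+o(1)}m\log W$. The weights are integers of magnitude at most $W$. This improves the factor $\sqrt n$ that scaling algorithms for the problem have had since 1991. The algorithm is a version of Edmonds' search in which every blossom changes its dual variable at its own rate. The rates come from a dynamically maintained flow that spreads the free vertices over the search structure.

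For an arbitrary degree function $f$, the same algorithm finds a maximum weight $f$-matching of a multigraph in expected time $m^{4/3+o(1)}\log W$.
\end{abstract}

\section{Introduction}

Edmonds' primal-dual method \cite{E} finds a maximum weight matching of a general graph, and it can be implemented in time $O(n(m+n\log n))$ \cite{G18}. For integer weights of magnitude at most $W$, scaling does better. Gabow \cite{G85} replaced the factor $n$ by $n^{3/4}$, and Gabow and Tarjan \cite{GT} replaced it by $\sqrt n$. Duan, Pettie and Su \cite{DPS} sharpened the bound to $O(\sqrt n\,m\log (nW))$, within a logarithm of the Micali--Vazirani bound for cardinality matching \cite{MV}. For $f$-matchings of simple graphs the corresponding factor is $n^{2/3}$. This was shown by Duan, He and Zhang \cite{DHZ} for the weighted problem, and without logarithms by Gabow \cite{G23} for cardinality.

Two special cases are now solved in almost linear time. Weighted bipartite matching is a minimum cost flow problem \cite{CKLPPS,BCK}. Cardinality matching in general graphs takes time $m^{1+o(1)}$ by a recent algorithm of OpenAI \cite{OAI}; Li, Li and Zhang \cite{LLZ} independently obtained $n^{2+o(1)}$. Weights and blossoms together have resisted. The known reduction from weights to cardinality \cite{P} costs a factor $W$, and so do the algebraic algorithms \cite{CGS}.

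We prove the following expected time bounds for general graphs:
\begin{equation}
\label{MainEqn}
\begin{cases}
n^{1/3+o(1)}\,m\log W&\text{weighted matching and weighted perfect matching}\\
m^{4/3+o(1)}\log W&\text{weighted $f$-matching and weighted $f$-factors.}
\end{cases}
\end{equation}
The first bound saves a factor $n^{1/6-o(1)}$ at every density. For simple graphs $m^{4/3}\le n^{2/3}m$, so the second improves \cite{DHZ} whenever $m\le n^{2-\Omega(1)}$. We do not reach almost linear time, which remains open.

Edmonds' search raises all outer nodes at the same rate. One free vertex may then own most of the search structure, and one augmentation destroys it. We let each free vertex supply one unit of a fluid that spreads along nearly tight edges, and we raise each node at a rate determined by the pressure of the fluid there. Overloaded parts slow down and stop growing. As a result, halving the number of free vertices takes only $n\,{\rm polylog}\,n$ grow, blossom and expand steps. Three obstacles have to be overcome:

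\medskip
$\bullet$ Dynamic flow algorithms maintain a flow but not its potentials. We need explicit potentials, accurate on every edge, and their integrals over time.

$\bullet$ The rates are approximate, so tight edges drift. We correct the drift by feedback. The exponent $1/3$ results from balancing the cost of accuracy against the cost of feedback.

$\bullet$ Inner blossoms get expanded while fluid is running through them, possibly in both directions.
\medskip

The closest earlier work is \cite{OAI}. We take two ideas from it: keep a fractional surplus at each outer node in proportion to its size, and contract only sets that a single path can enter. Our scaling uses the heavy paths of \cite{GT} and discards old blossoms in the spirit of \cite{DPS}. We use data structures of \cite{CKLMP} and \cite{KMP} as black boxes.

\paragraph{Content and structure of the paper}
Section \ref{BackSec} reduces \eqref{MainEqn} to a property $(*)$ of one phase and states the dynamic tools. Section \ref{NetSec} constructs the network that determines the rates. Section \ref{AlgSec} gives the search and proves $(*)$. Appendix \ref{FitSec} shows how to maintain the potentials.

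\paragraph{Terminology and conventions}
A function applied to a set means the sum of its values, and an edge is treated as the set of its ends. A {\em half-edge} is an edge with only one end. It leaves every set containing that end. A {\em perfect matching} covers each vertex exactly once, by edges or half-edges.

We solve minimum weight perfect matching in graphs where every vertex has a half-edge, so $m\ge n$. For maximum weight matching, negate the weights and give half-edges weight 0. For ordinary perfect matching give them weight $2nW$. Adding a constant at each end makes the weights nonnegative. We assume $W\ge2$.

Let $\nu$ be the size of the input graph. $\tO$ hides a factor ${\rm polylog}\,\nu$ and $\hO$ hides $\nu^{o(1)}$, also when we work on a subgraph. A word has $\Theta(\log(\nu W))$ bits. Real quantities in a phase are kept to ${\rm polylog}\,\nu$ bits of precision. An error is {\em negligible} if it can be made at most $\nu^{-C}$ for any chosen constant $C$. A phase makes polynomially many operations, so we omit negligible errors from our inequalities.

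\section{Background}
\label{BackSec}

\subsection{Weighted Blossoms}

A {\em blossom} is either a vertex, or the union of an odd number $\ge3$ of disjoint blossoms, its {\em children}, joined in a cycle by {\em cycle edges}. For any vertex $x$ of a blossom $B$, the cycle edges within $B$ contain a perfect matching $M_x$ of $B-x$. It has one edge leaving each subblossom that avoids $x$, and no edge leaving the others.

Let $\Omega$ consist of blossoms that partition $V$, called {\em nodes}, together with their subblossoms. Duals are values $y:\Omega\to\mathbb R$ that are nonnegative except possibly on single vertices. The {\em slack} of $e$ is $w(e)$ minus the duals of the blossoms that $e$ leaves. An edge of slack 0 is {\em tight}. Let $Y(v)$ be the sum of the duals of the blossoms containing $v$.

Following \cite{G18}, a {\em structured matching} consists of $\Omega$, $y$ and a matching of the nodes, such that all slacks are nonnegative and all matched edges and cycle edges are tight. An unmatched node is {\em free}. If no node is free we get a perfect matching of weight $y(\Omega)$, which is minimum. One Edmonds search reduces the number of free nodes in time $O(m\log n)$ \cite{GMG}. (A search also ends when it reaches a tight half-edge, or a node matched by one.)

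For a matching $N$ that misses only the vertex $x$, define
\[
{\rm gap}(N)=w(N)+Y(x)-y(\Omega).
\]
If $N$ is perfect, omit $Y(x)$. The gap is nonnegative, because $N$ leaves every blossom that avoids $x$, and leaves each vertex other than $x$ exactly once.

Weights $w'$ are a {\em perturbation} of $w$ if $w(e)-\pi(e)\le w'(e)\le w(e)$ for some $\pi:V\to\mathbb R_+$. The {\em cost} is $\pi(V)$. It suffices to achieve $|w'(e)-w(e)|\le\pi(e)$. We can then subtract $\pi$ from the weights and from the vertex duals, which doubles the cost and changes no slack or gap.

\subsection{Scaling}

Let $H=C_0\log\nu$ for a large constant $C_0$, and let $\eps=H^{-3}$. A {\em phase} is an algorithm with the following property.

\begin{quote}
$(*)$\quad We are given a structured matching with $\phi\ge10$ free nodes, and a number $\Gamma>0$ with $\Gamma\ge{\rm gap}(N)$ for some matching $N$ that misses at most one vertex. In expected time $\hO(m\sqrt{n/\phi})$ the phase finds a structured matching with at most $\phi/2$ free nodes, for a perturbation of cost $O(\eps\Gamma)$. Afterwards ${\rm gap}(N)\le(1+O(\eps))\Gamma$.
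\end{quote}

\begin{lemma}
\label{ScaleLemma}
Given $(*)$, a minimum weight perfect matching can be found in expected time $\hO(n^{1/3}m\log W)$.
\end{lemma}

\begin{proof}
To {\em solve} an instance with gap at most $\Gamma$, run phases until at most $\max\{10,n^{1/3}\}$ nodes are free and finish with Edmonds searches. The time is $\hO(n^{1/3}m)$ and the perturbation costs $O(\Gamma/H^2)$.

A scale starts with a perfect structured matching, with duals $\bar y$, for a perturbation $\bar\pi$ of the true weights $w$. It produces one for a perturbation of half the cost. Initially we use zero weights, zero duals and the matching of all half-edges. After $O(\log (nW))$ scales the cost is below 1 and the matching is optimum.

Note that $\bar y$ is feasible for $w$, and each old cycle edge or matched edge $e$ has $w$-slack at most $\bar\pi(e)$. Raise each $\bar\pi(v)$ to at least the average value, at most doubling the cost. Partition the old blossoms into heavy paths, each descending through largest children to a vertex. For the top $B$ of a path, let $G_B$ be the subgraph induced on $B$, with the half-edge at $v$ having weight
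\[
u_B(v)=\bar y\{A: v\in A\subseteq B\}.
\]
The old duals inside $B$ are feasible for $G_B$. So every perfect matching of $G_B$ weighs at least $\sigma(B)=\bar y\{A:A\subseteq B\}$.

We solve the graphs $G_B$ bottom-up, accumulating a new perturbation $\pi$. The solution for $G_B$ has $Y\le u_B$, and its duals sum to at least $\sigma(B)-\pi(B)$.

Let the path of $B$ end at vertex $x$. The children $C$ that hang off the path partition $B-x$. Start $G_B$ with the union of their solutions, unmatching their half-edges, and give $x$ its old dual. This is a structured matching, since an edge $vv'$ between two of the parts has $u_C(v)+u_{C'}(v')\le w(vv')$. The old matching $M_x$ satisfies
\[
{\rm gap}(M_x)\le w(M_x)-\sum_C(\sigma(C)-\pi(C))\le\bar\pi(B)+\pi(B).
\]
Solve with this bound as $\Gamma$. That multiplies $\bar\pi(B)+\pi(B)$ by $1+O(H^{-2})$.

Finally solve $G$ the same way, starting from the solutions for the old nodes and taking the old perfect matching as $N$. A vertex belongs to at most $\log_2n+2$ instances. So $\pi(V)\le\bar\pi(V)/4$, and the scale takes time $\hO(n^{1/3}m)$.

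As for the size of the numbers, the Edmonds searches in $G_B$ move a dual by at most the gap of $M_x$ plus the half-edge at $x$. That is $O(\Gamma)$ plus the old duals on the path. So a scale multiplies magnitudes by at most ${\rm poly}(n)$, and each number fits in $\tO(1)$ words.
\end{proof}

\subsection{Dynamic Tools}

In this section graph sizes, numbers of operations, numerical inputs and reciprocals of lengths are polynomial in $\nu$. The next two theorems hold for some $\gamma=\nu^{o(1)}$. Both data structures are deterministic. They take time $\gamma$ per initial edge and amortized time $\gamma$ per operation.

\begin{theorem}[Minimum ratio cycles {\cite[Theorem 3.5 and the solver of Section 3]{CKLMP}}]
\label{CycleThm}
Fix $q,\sigma>0$. We can store a flow on a digraph whose arcs have gradients $g$ and lengths $\ell$, under insertion and deletion of arcs, reading of flow values, and steps. A step either certifies that every circulation $\Delta$ has $g\cdot\Delta\ge-q\|\ell\Delta\|_1$, or adds a circulation with $\|\ell\Delta\|_1\le\sigma$ and $g\cdot\Delta\le-q\sigma/\gamma$. An arc is reported by the time its flow has changed by $\sigma/\ell$ since its insertion or last report. There are at most $\gamma$ reports per operation, amortized.
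\end{theorem}

\begin{theorem}[Terminal vertex sparsifiers \cite{KMP}]
\label{SparseThm}
Let a graph with edge lengths and maximum degree 3 undergo edge deletions and additions to a terminal set $A$. We can explicitly maintain a graph that contains $A$, has size at most $\gamma|A|$, and preserves each distance between terminals from above to within a factor $\gamma$.
\end{theorem}

Our third tool is proved in Appendix \ref{FitSec}. Let each oriented edge $uv$ of a graph have a value $g$ and a length $\ell$. An {\em $a$-fit} is a function $p$ on the vertices that vanishes at a fixed vertex $o$ and has $|p(v)-p(u)-g|\le a\ell$ on every edge.

\begin{lemma}
\label{FitLemma}
Let a graph undergo batches of insertions and deletions, with a clock advancing between batches. Suppose a polynomially bounded 1-fit exists after each batch. For some $\kappa=\nu^{o(1)}$ we can implicitly maintain a $\kappa$-fit $r$, and return the integral of $r(v)$ over time for any given $v$. An update or query takes amortized time $\nu^{o(1)}$.
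\end{lemma}

\section{The Rate Network}
\label{NetSec}

The rest of the paper proves $(*)$. Rescale the weights so that $\Gamma=nH^c$, for a constant $c\ge4$ fixed in Section \ref{AnalysisSec}. The phase will last for less than $T=10\Gamma/\phi$ units of time. Set
\[
Q=\sqrt T,\quad
\omega=\frac{\eps\phi}{nH},\quad
\lambda=\frac{\omega n}{mH^4},\quad
\omega_0=\frac{\lambda}{5H^2},\quad
\xi=\frac{\omega_0}{10},\quad
\eta=\frac1{HQ},\quad
\mu=\eta\xi,\quad
\alpha=\frac{\eps}{\kappa H^2}.
\]
Up to logarithms $\omega$ is $\phi/n$, the values $\lambda,\omega_0,\xi$ are $\phi/m$, and $\mu$ is $\phi/(mQ)$.

Each node is {\em outer}, {\em inner} or {\em idle}. Free nodes are outer. The other outer nodes are matched one-to-one with the inner nodes, their {\em mates}. As time passes, the dual of an outer node $v$ increases at a rate $r(v)$, and the dual of an inner node $v$ decreases at a rate $r(v)$. The weight of the matched edge between mates is changed continuously to keep it tight.

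\paragraph{Trees and links}
Every inner or idle node has a {\em tree}, and so do some pieces of outer nodes. List the ends of edges at its vertices so that every subblossom occupies an interval. The list positions are leaves of a binary tree of depth $\lceil\log_22m\rceil$. Tree vertices are created when first needed, so there are $O(mH)$ of them.

The network's vertices are the outer nodes, the inner nodes and the tree vertices. Its arcs, called {\em links}, are of four kinds:

\medskip
$\bullet$ A {\em matched link} goes from an outer node to its mate.

$\bullet$ A {\em tree link} goes from a tree vertex to its parent.

$\bullet$ A {\em root link} goes from the root of an inner node's tree to that node. Other trees have no root link.

$\bullet$ An {\em entry link}, for an unmatched edge $e$, goes from the outer node at one end of $e$ to the leaf for the other end. Section \ref{AlgSec} specifies which edges have one.
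\medskip

The {\em path} of $e$ runs from its entry link up through the root. It has at most $H$ links. Every link other than a matched link has a {\em slack}, and the slacks on the path of $e$ sum to the slack of $e$. Tree vertices also have rates, and the slack of link $uv$ changes at the rate $r(v)-r(u)$, its {\em drift}. A missing root link keeps a slack too, which decreases at the rate of the root.

Each network vertex has a {\em mass} $\omega(v)$. It is a positive multiple of $\omega$ for an outer node and $\omega_0$ for other vertices. The algorithm will guarantee:
\begin{equation}
\label{MassEqn}
\text{the total mass is $O(n\omega)$, and an outer node $b$ has $O\Big(\frac mn\cdot\frac{\omega(b)}\omega\Big)$ links.}
\end{equation}
In particular $\lambda$ times the number of links of $b$ is $O(\omega(b)/H^4)$.

\paragraph{Energy}
Each link carries a real flow $x$. Outer nodes have supply 1, inner nodes have supply $-1$, and tree vertices have supply 0. The {\em excess} $t(v)$ is supply plus inflow minus outflow. So the excesses sum to the number of free nodes. The {\em pressure} $h(v)$ is $t(v)/\omega(v)$, clipped to $[0,H]$ for outer nodes and to $[0,2H]$ for other vertices.

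Let $a(x)=\min\{10H,\mu/(x+\xi)\}$, with $a(x)=10H$ for $x\le-\xi$. A link is in one of three modes, which define its marginal cost $c$ and its length $\ell$:

\medskip
\noindent\begin{tabular}{ll}
{\em widening}:& $\ell=a(x)$ and $c=-a(x)$.\\
{\em narrowing}:& $\ell=a(x)$; $c=-a(x)$ for $x\le-\xi/2$, $c=a(x)$ for $x\ge0$, and $c$ is linear in between.\\
{\em blocked}:& same as narrowing for $x\le0$; $c=\ell=a(-x)$ for $x\ge0$.
\end{tabular}
\medskip

\noindent Matched links are always widening. The {\em energy} is
\[
\sum_v\int_0^{t(v)}h\;+\;\sum_{\rm links}\int_{-\xi/2}^{x}c,
\]
where $h$ is viewed as a function of the excess. Lowering an excess never raises the vertex's term, and raising it by $d$ adds at most $2Hd$. The energy is always at least $-\tO(m\mu)$. Indeed the negative terms are logarithmic, and in this acyclic network a very large flow forces a comparable excess or negative flow, whose cost is linear. The energy is not convex, and we need only approximate stationary points.

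The flow is an {\em equilibrium} if some function $p$ satisfies
\[
|p(v)-h(v)|\le\alpha\ \text{ for each vertex},\qquad
|p(u)-p(v)-c|\le\alpha\ell\ \text{ for each link }uv.
\]

\begin{lemma}
\label{SolveLemma}
After any changes to the network we can restore equilibrium without raising the energy. The amortized time, and the number of reports, is $\hO(1)$ per change plus $\hO(1/\mu)$ per unit of energy released.
\end{lemma}

\begin{proof}
Add a vertex $o$ and for each $v$ an arc $vo$ with flow $t(v)$, gradient $h(v)$ and length 1. Links have gradient $c$. On every arc, the gradient and the length have derivatives $O(\ell^2/\mu)$.

Use Theorem \ref{CycleThm} with $q=\alpha/2$ and $\sigma=\alpha\mu/(H\gamma)$, reinserting each reported arc with current values. Stored values are then within $O(\alpha\ell/(H\gamma))$ of the true ones, even during a step. So a step lowers the energy by at least $q\sigma/(2\gamma)$. If no step is made, every cycle has true gradient at least $-\alpha$ times its length. Shortest path potentials then give $p$.
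\end{proof}

Tests on pressures use the stored values, and the error $\alpha$ is harmless. Call a link {\em busy} if $x>\xi$.

\begin{lemma}
\label{EqLemma}
The following hold in equilibrium.

(a) Every link has $x>-\xi$, and a blocked link has $x<\xi$. Across a busy link $p$ changes by at most $2\mu/x\le2\eta$.

(b) A tree vertex with pressure $\ge1/2$ is entered by a busy link.

(c) Every pressure is at most $H+1$, so a vertex that is not outer has excess at most $2H\omega_0$.

(d) Going up a path, the flow drops by less than $\lambda-\xi$. Here a missing root link has flow 0. Every flow is at most 2.
\end{lemma}

\begin{proof}
(a) Differences of $p$ are at most $2H+2\alpha$, so no $|c|$ equals $10H$. A busy link is not blocked, so $|c|=\ell\le\mu/x$.

(b) The excess is at least $5\xi$, the outflow exceeds $-\xi$, and at most two links enter.

(c) An inner node of positive pressure is also entered by a busy link. From a vertex with pressure above $H+1$, follow busy links backward. In at most $H$ steps we reach an outer node, and $p$ changes by at most $2\eta H$. But outer nodes have pressure at most $H$.

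(d) Each tree vertex loses at most $2H\omega_0+\xi$. An inner node has inflow at most $1+2H\omega_0$.
\end{proof}

\paragraph{Rates}
We would like to use the rates $e^{p(v)-H}$. The function $p$ is not available, but Lemma \ref{FitLemma} gives a substitute.

\begin{lemma}
\label{RateLemma}
In amortized time $\hO(1)$ per change or report we can maintain rates $r$, and query their time integrals, so that in equilibrium:

(a) $r(v)=(1\pm\eps)e^{h(v)-H}$.

(b) The drift of link $uv$ has magnitude $O(\rho)$, where $\rho=e^{h(v)-H}\max\{1,e^c\}\min\{1,\ell\}=O(\ell)$. If $|c|\ge\ell/2$ the drift has the sign of $-c$ and magnitude $\Omega(\rho)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{FitLemma} to the following graph, built from the stored values. For each vertex there is an edge $ov$ with $g=e^{h(v)-H}$ and length $\Theta(\alpha g)$. For each link $uv$ there is an edge with $g=e^{h(v)-H}(1-e^c)$ and length $\Theta(\alpha H\rho)$. By the definition of equilibrium $e^{p-H}$ is a 1-fit. Since $\kappa\alpha H=\eps/H$, any $\kappa$-fit satisfies (a) and (b). At most two links enter a vertex, so a report changes $O(1)$ edges.
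\end{proof}

Time advances only in equilibrium. Duals and slacks are computed on demand from the integrals, with dynamic trees on the blossom forest. A vertex is {\em hot} if its pressure is at least $H/2$. The movement of other vertices is negligible.

\begin{lemma}
\label{ProgressLemma}
With $\phi'\le\phi$ free nodes, $y(\Omega)$ increases at rate at least $\phi'-O(\eps\phi)$. The weights of matched edges only decrease, at total rate $O(\eps\phi)$.
\end{lemma}

\begin{proof}
The rate of $y(\Omega)$ is the sum of supply times rate. This equals
\[
\sum_vt(v)r(v)-\sum_{\rm links}x\cdot{\rm drift}.
\]
Each link has $x\cdot{\rm drift}\le O(\mu)$. For $x\ge0$, either $x\ell\le\mu$ or the link is blocked and has negative drift. For $x<0$, a negative drift requires $x>-\xi/2$, and then it is $O(\eta)$ in magnitude.

Vertices with negative excess have negligible rate. Outer nodes of pressure $H$ have rate at least $1-\eps$. All other vertices together have excess at most $2H\cdot O(n\omega)=O(\eps\phi)$. This proves the first claim.

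Matched links are widening, so their drifts are positive. The drifts sum to the total rate of the free nodes, at most $(1+\eps)\phi'$, minus the rate of $y(\Omega)$.
\end{proof}

\paragraph{Feedback}
Modes control the slacks of the links other than matched links. At each multiple of $Q$, every unblocked link becomes widening if its slack is below 2, and narrowing otherwise. A new link gets its mode by the same rule, except that it is blocked if its slack is at least 5.

A link is {\em inspected} at each multiple of $Q$, and whenever it or its head is changed or reported. An inspection applies two rules:

\medskip
$\bullet$ A blocked link with slack $\le4$ becomes narrowing.

$\bullet$ A link with slack $\ge5$ becomes blocked if it is narrowing with $x\le0$, or widening with $x\le-\xi/2$.
\medskip

\noindent Neither rule raises the energy.

Call a link {\em slow} if $\ell\le4\eta$ at its last inspection. Its drift is then at most $1/Q$ in magnitude. Otherwise it is {\em fast}. A fast link has $|c|=\ell$, so until the next report its drift has known sign and is known to within a constant factor. Thus $O(\log\nu)$ queries locate the moment its slack reaches 4 (if blocked and falling) or 5 (if unblocked), with negligible error. We inspect it then too.

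\begin{lemma}
\label{SlackLemma}
The drift never lowers a slack that is below 1. An unblocked link has slack at most 7.
\end{lemma}

\begin{proof}
A blocked link has slack at least 3. A widening link has positive drift. A narrowing link had slack at least 2 at some time since the last multiple of $Q$, and it can fall only while slow. This proves the first claim.

A fast unblocked link has $x<-\xi/2$, so it is blocked on reaching 5. A slow link is inspected before it passes 6. Suppose a link with slack $\ge5$ survives an inspection. If it is narrowing then $x>0$, and it falls until the next inspection. If it is widening it is slow, and it gains at most 1 before the next multiple of $Q$ makes it narrowing.
\end{proof}

\paragraph{Carrying edges}
An edge $e$ is {\em carrying} if its path ends at an inner node and consists of busy links. Its slack is then at most $7H$. Write $x(e)$ for the flow on its entry link. An equilibrium is {\em clean} if every outer node has pressure at least 1.

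Assume a clean equilibrium. Matched links are widening, so $p$ is larger at an inner node than at its mate. Hence every vertex with a busy path to an inner node has pressure at least $1/2$. For such a tree vertex the busy inflow exceeds the outflow. So we can list the carrying edges of an inner node, or of one of its children, in time $\tO(1)$ each. Furthermore an inner node with matched flow $x_M$ and $z$ carrying edges satisfies
\begin{equation}
\label{DegEqn}
1\le x_M+\sum_{e\ \rm carrying}x(e)\le1+\lambda(z+1).
\end{equation}

The {\em walk} from an outer node $b$ stops if $b$ is free. Otherwise it descends the tree of $b$'s mate, choosing among busy links in proportion to their flows. It reaches a carrying edge and continues from the outer node at the other end.

\begin{lemma}
\label{WalkLemma}
In a clean equilibrium every outer node has mass at most 2. With high probability a walk reaches a free node in $\tO(1/\omega)$ steps. For each outer node $d$,
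\[
\sum_{b\ \rm not\ free}\omega(b)\Pr[\text{the walk from $b$ visits $d$}]\le4.
\]
\end{lemma}

\begin{proof}
By \eqref{MassEqn} the negative flows at $b$ total at most $\omega(b)/4$. So $(1-\alpha)\omega(b)\le t(b)\le1+\omega(b)/4$, which bounds the mass.

For $b$ not free let $i(b)=1-x_M\le2$. This is at most the flow on the root link of its mate, which is therefore busy. Divide $i(b)$ among the mate's carrying edges according to the probabilities of the walk. Edge $e$ gets at most $x(e)$. Let $o(b)$ be the total given to edges whose outer end is $b$. Then $o(b)\le2$, and for $b$ not free
\[
i(b)-o(b)\ge t(b)-\omega(b)/4\ge\omega(b)/2.
\]
One step of the walk maps the measure $i$ to $o$, and $o\le(1-\omega/4)\,i$ on nodes that are not free. Since $\omega/2\le i(b)\le2$, the length bound follows. Walks started with the measure $i-o$ visit $d$ with total measure $i(d)$, or $o(d)$ if $d$ is free. This gives the inequality.
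\end{proof}

\paragraph{Link operations}
The algorithm edits trees by three operations. Each step starts in equilibrium and does its removals first.

{\em Remove} deletes the entry link of $e$. If $x(e)>0$ it subtracts that amount from the links going up the path, reducing the amount as needed so that no flow is lowered below 0. This raises no excess in the tree. By Lemma \ref{EqLemma}(d) the root link loses at least $x(e)-\lambda$.

{\em Insert} creates the entry link of $e$, and any missing tree links with slack 0. We can lower the slack of a link if we raise the slacks of the two links below it equally. Working down from the root, do this so that each blocked or missing link of the path ends with slack at most 4, and the other path links keep their slacks. The blocked ones become narrowing. A link off the path that gains slack lies below a link that was blocked or missing, so its flow is $O(H\lambda)$. If its slack is now at least 5, block it and reduce its flow to at most 0. The entry link receives the rest of the slack of $e$. When $e$ is tight and ends in an inner node, the whole path is unblocked, and we may send a prescribed flow along it.

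{\em Split} divides the tree of a blossom among its children. A child's interval consists of $O(H)$ intact subtrees. The child gets copies of the $O(H)$ vertices above them, with the same slacks and modes. Each copy passes on its inflow, or passes 0 if that is negative or its link is blocked.

Apart from the flow that it deliberately moves, an operation raises the energy by $O(H^3\lambda)$. Here a Split counts as one operation per child.

Tree links and root links have nonnegative slack. So by Lemma \ref{SlackLemma}, if $e$ has slack $s$ when its entry link is inserted, then as long as that link exists
\begin{equation}
\label{ViolEqn}
{\rm slack}(e)\ge\min\{s-7H,\,0\}.
\end{equation}
Thus edges may become slightly violated. The perturbation will pay for this.

\section{The Weighted Matching Algorithm}
\label{AlgSec}

\subsection{The Steps of a Phase}

Scanning a large outer node is expensive, so the node must first earn mass. When a vertex $v$ of degree $d(v)$ passes from an inner or idle node into an outer node, it brings a {\em debt} of $\lceil d(v)n/m\rceil$. A newly labelled outer node has mass $\omega$. Paying one unit of debt adds mass $\omega$. Contracting a blossom adds up the masses of its outer nodes, and all the debts.

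While an outer node has debt it is {\em incomplete}. Its new pieces keep their trees, and the blossoms formed in it are {\em provisional}. When the debt reaches 0 these trees are destroyed, the blossoms become permanent, and the vertices become {\em scanned}. A vertex stays scanned while it is in an outer node. An unmatched edge leaving an outer node at a scanned vertex has an entry link if its other end is in a tree. Otherwise, and in particular for a half-edge, it is {\em watched}.

The only other entry links come from expansions, at most two per child, and from augmentations, which trade one link for another. So \eqref{MassEqn} holds, and it also bounds the watched edges.

To {\em retire} an outer node, delete its links and dissolve its provisional blossoms. The resulting nodes are idle. Those without trees get new ones, and watched edges from other nodes into them get entry links. An incomplete node is never hot while time advances, so the discarded duals are negligible.

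Whenever an edge becomes matched or becomes a cycle edge, we reset its weight to make it tight.

Initially the free nodes are outer and the others are idle. The phase repeats the following until at most $\phi/2$ nodes are free. It restores equilibrium and makes the inspections that are due, until none remains. Then it executes the first step that applies.

\medskip\noindent{\em Retreat.} Some outer node has pressure below 1. Retire the set of Lemma \ref{RetreatLemma} and make the mates idle. Any resulting node that is free is labelled outer afresh.

\medskip\noindent{\em Pay.} Some incomplete node is hot. Pay one unit of its debt.

\medskip\noindent{\em Expand.} Some inner node, not a single vertex, has dual 0. See Section \ref{BlossomSec}.

\medskip\noindent{\em Contact.} A watched edge $e$ has slack at most 1, or a tree with no root link has a hot root and root slack at most 4. In the second case descend along busy links to an edge $e$. It has slack at most $7H$, and its outer node has pressure at least $H/2-1$. In both cases let $a$ be the outer node of $e$. There are four possibilities.

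\smallskip
$\bullet$ Both ends of $e$ are now in $a$. Discard its link or stop watching it.

$\bullet$ $e$ is a half-edge, or it ends at an idle node matched by a half-edge. A walk from $a$, with loops erased, completes an augmenting path. Augment and retire $a$.

$\bullet$ $e$ ends at any other idle node. {\em Grow}: make that node inner and its mate outer. Add flow $H\omega/16$ along the path of $e$, including the new root link, and give the matched link flow $1-H\omega/16$.

$\bullet$ $e$ ends at another outer node $b$. Apply Lemma \ref{ResolveLemma}. Either contract a blossom, or augment and retire $a$ and $b$.

\medskip\noindent{\em Advance.} Move time to the next inspection or the next possible Expand or Contact step.
\medskip

Note that all steps except Retreat start from a clean equilibrium. In an augmentation, an inner node on the path exchanges its matched edge for a carrying edge. We Remove the carrying edge, put its flow on the new matched link, and Insert the old matched edge with its flow (or with 0, if that is negative). This changes excesses by $O(\lambda)$. Retiring the end nodes only lowers the remaining excesses, apart from the cost of link operations.

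When the phase ends, we raise the weight of each violated edge to make it tight. The result is a structured matching.

\begin{lemma}
\label{PayLemma}
Apart from link operations, a Pay or Grow step lowers the energy by $\Omega(H^2\omega)$.
\end{lemma}

\begin{proof}
The derivative of a node's energy with respect to its mass is $-h^2/2$. A Pay step at most doubles the mass, so $h=\Omega(H)$ throughout. A Grow step takes excess $H\omega/16$ from $a$, whose pressure stays above $H/3$. It gives it to a node whose pressure stays at most $H/16$. The link terms change by $O(H^2\mu)$.
\end{proof}

The next lemma uses the region growing of Leighton and Rao \cite{LR}.

\begin{lemma}
\label{RetreatLemma}
Given an outer node of pressure below 1, we can find a set $S$ of outer nodes containing it, such that retreating from $S$ raises the energy by $O(H\omega(S))$. $S$ has $O(\omega(S))$ free nodes. The time is $\hO(1)$ per node and link of $S$.
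\end{lemma}

\begin{proof}
Call an edge heavy if $x(e)\ge2\lambda$. By Lemma \ref{EqLemma}(d) it is carrying, and all flows on its path are at least $x(e)/2$. View it as an arc of length $4H\mu/x(e)$ from its outer node to the mate of its inner node. Along this arc $p$ increases by at most the length.

Grow a ball $S$ from the given node by Dijkstra's algorithm, until the heavy arcs leaving $S$ have flow at most $\omega(S)$. Let $\beta=H^{-3}$. By \eqref{MassEqn}, flow times length summed over the arcs out of $b$ is at most $\beta\omega(b)$. Define the volume as $\beta\omega(S)$ plus flow times covered length summed over all arcs. It is at most $2\beta\omega(S)$, and until we stop it grows at rate at least $\omega(S)$. So the radius is $O(\beta\log\nu)$. Hence every $b\in S$ has $t(b)\le2\omega(b)$.

Let $u(b)$ be the total flow on the entry links of $b$. If $b$ is free then $1=t(b)+u(b)$. Otherwise the root link of its mate has flow at most $t(b)+u(b)+\lambda$. Remove all entry links of $S$. An edge into a mate of $S$ lowers that root flow by at least $x(e)-\lambda$. The other edges have total flow at most $2\omega(S)$. So the remaining root flows, plus the number of free nodes, total $O(\omega(S))$.

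Deleting the root links and restarting the free nodes turns these amounts into excess. Each root flow exceeds $-\xi$, so the bound also holds for the positive parts.
\end{proof}

\subsection{Contracting and Expanding Blossoms}
\label{BlossomSec}

Fix a clean equilibrium, and call its inner and outer nodes {\em old}. Let $F$ be the graph of carrying edges and matched edges on these nodes. In an Expand step for node $R$, replace $R$ in $F$ by its children $c_0,\ldots,c_{2k}$ and its cycle edges. Number the children so that $c_0$ is matched to the mate $b_0$ of $R$, and $c_{2i-1}$ is matched to $c_{2i}$. For a Contact step take $k=0$ and ignore all mention of $b_0$.

The step does its combinatorial work on $F$ before it changes the network. It may label children and contract blossoms. At any point, let $\cD$ be the digraph on the outer nodes with an arc $b'b$ for each unmatched $F$-edge from $b'$ to the mate of $b$. A node is {\em reachable} if $\cD$ has a path to it from a free node. A set $Z$ is {\em closed}, with {\em entry} $d\in Z$, if no node of $Z-d$ is free and all arcs into $Z-d$ come from $Z$. Its {\em size} is the number of those arcs. We contract only closed sets, together with the mates of $Z-d$.

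A walk that avoids $b_0$ traces a path of $\cD$ backward. If it meets a contracted node, it visits the old node that serves as its entry. So by Lemma \ref{WalkLemma}, the old outer nodes in a contracted node have mass at most 10.

The following procedure plays the role of the double depth-first search of \cite{MV}. It is made local by the random stopping rule of \cite{FNSYY}. Compare the search for tight sets in \cite{OAI}.

\begin{lemma}
\label{ResolveLemma}
Given an edge $e$ joining outer nodes $a$ and $b$, we can obtain one of the following. The time bounds hold with high probability.

(i) A closed set containing $a$ and $b$, reachable from its entry, that forms a blossom with its mates and $e$. The time is $\hO(1)$ times its size.

(ii) Disjoint paths of $\cD$ from free nodes to $a$ and $b$, with $\tO(1/\omega+k)$ nodes. The time is $\hO(m/\phi+k)$.

(iii) Failure. This occurs only if some outer node is unreachable.
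\end{lemma}

\begin{proof}
Let $P=(p_0,p_1,\ldots)$ be a simple backward path from $p_0=a$. The {\em sweep} along $P$ keeps an index $i$ and a set $Z$. It starts with $i=0$ and $Z=\{a\}$, and adds $b$. It then repeatedly scans an arc into $Z-p_i$ and adds the tail. Whenever it adds a node $p_j$ with $j>i$, it adds all of $p_i,\ldots,p_j$ and sets $i=j$. It stops if $Z-p_i$ gets a free node. Induction gives two invariants:

\smallskip
(A) Each node of $Z-p_i$ has a path to $\{a,b\}$ within $Z-p_i$.

(B) For each $j<i$, node $p_i$ has a path to $\{a,b\}$ that avoids $p_j$.
\smallskip

Suppose the sweep runs out of arcs. Then $Z$ is closed with entry $p_i$. We test the conditions of (i) by a cardinality search from $p_i$, and fail if they do not hold.

We claim they hold when all nodes are reachable. Certainly $Z$ is then reachable from $p_i$. Take $p_i$ as the only free node, and let $B$ be the maximal blossom of the search that contains $e$. Every outer node of $Z$ is even in this search, so $B$ contains all outer neighbors of its inner nodes. Thus its outer nodes form a closed set, with some entry $d$. Since $p_i$ is the root of the search, it is not in $B-d$. So $P$ passes through $d$ and does not return to $B$ before $p_i$. The sweep therefore never left $B$, as claimed.

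Let $j_0=m/(n\omega)+k$. For budgets $j=1,2,4,\ldots$ up to $j_0$, make $O(\log\nu)$ trials of the following kind. Search backward from $a$ until a free node is found or $j$ arcs are scanned. (Fail if the search runs out of arcs.) Let $P$ lead to the free node, or else to the head of a random scanned arc. Then sweep for at most $j$ arcs.

Suppose a closed set $Z^*\ni a,b$ with entry $d$ has size at most $j/4$. With probability at least $3/4$, $P$ ends outside $Z^*-d$. Then it passes through $d$ and never returns, and the sweep ends inside $Z^*$. This proves the time bound of (i).

If no trial succeeds, search backward from $a$ until we find a free node or have visited old nodes of mass 32. In the second case take walks from visited old nodes, chosen in proportion to mass, until one avoids $b_0$. This gives a path $P$ ending at a free node. Sweep until the sweep ends or $Z-p_i$ has old mass 32. In the last case take $O(\log\nu)$ walks from old nodes of $Z-p_i$, chosen the same way. Unless $Z$ is closed, look for the two paths in the explored part of $\cD$.

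If they do not exist, Menger's theorem gives a node that separates the free nodes from $\{a,b\}$. It is some $p_j$, and $j\ge i$ by (B). By (A), $Z-p_i$ has no free node, and every walk visits $p_j$ or $b_0$. For fixed $j$, Lemma \ref{WalkLemma} shows that a walk does so with probability at most $1/4$. So the paths are found with high probability. If they are not, or if a walk is too long, repeat.

This last stage visits $\tO(1/\omega+k)$ nodes. By \eqref{MassEqn}, applied to the tails, its two searches scan $O(j_0)$ arcs.
\end{proof}

\paragraph{Expanding}
An Expand step finds an augmenting path in $F$, or reaches a labelling in which
\begin{equation}
\label{FinalEqn}
\text{every $F$-edge leaving an outer node goes to an inner node.}
\end{equation}
We do not know which carrying edges of $R$ can be reached without passing through $R$. So we make two attempts.

The {\em forward attempt} labels $c_0$ inner. Let $j$ be the least odd index such that $c_j$ has a carrying edge. If $j$ exists, it labels $c_j,c_{j+1},\ldots,c_{2k}$ alternately inner and outer. The other children are idle. While some $F$-edge violates \eqref{FinalEqn}, the attempt treats it as follows. If the edge goes to an idle child, that child becomes inner and its mate becomes outer. Otherwise the attempt applies Lemma \ref{ResolveLemma}, contracting in case (i) and stopping in the other cases. The {\em backward attempt} is the same with the cycle reversed. We run the two in lockstep and adopt the first that finishes without failure.

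\begin{lemma}
\label{AttemptLemma}
At least one attempt does not fail. An attempt never has more than two maximal contracted nodes.
\end{lemma}

\begin{proof}
Before the expansion all outer nodes are reachable, by Lemma \ref{WalkLemma}. A simple path to $b_0$ enters $R$ at some $c_i$. By symmetry let $i$ be odd or 0. In the forward attempt $b_0$ is then reachable. So all old outer nodes are reachable, and so are the outer children, through $c_j$. Labelling and contracting preserve reachability. So this attempt does not fail.

Next we show that every blossom of the forward attempt contains $c_0$ or $c_j$. Take the first that does not, with closed set $Z$. It contains no contracted node. Its edge $e$ has an end at an outer child of even index. This holds because carrying edges at odd children go only to children labelled inner at the start, and an unmatched cycle edge avoiding $c_0$ has an even end.

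Going backward around the cycle from an outer even child, we follow arcs of $\cD$ through outer even children until we reach $c_{j+1}$ or a contracted node. So the entry of $Z$ is an even child. An arc from such a child leads to the next even child or to $b_0$, and $b_0\in Z$ would put $c_0$ in the blossom. So $Z$ consists of even children. But $e$ cannot join two of them.
\end{proof}

Suppose the step finds an augmenting path. By Lemma \ref{AttemptLemma} the contracted nodes have old mass $O(1)$. So the total time is $\hO(m/\phi+k)$, and the path lifts to a path in $F$ with $\tO(1/\omega+k)$ nodes. Discard the contractions and augment. Every old inner node other than $R$ is still matched to an old outer node. So exactly three old outer nodes are matched to children. Retire these three, Split the tree of $R$, and make the children idle. The flow of the root link becomes excess, which adds $O(H)$ to the energy.

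In the other case, and when a Contact step forms a blossom, the next lemma updates the network.

\begin{lemma}
\label{ContractLemma}
Suppose \eqref{FinalEqn} holds, with $z$ edges of $F$ inside the new blossoms. The network can be updated by $O(z+k)$ link operations, raising the energy by $O(H^3\lambda(z+k))$.
\end{lemma}

\begin{proof}
Call an amount small if it is $O(H\lambda(z+k))$. First extend the flow to the cycle. Let $\zeta_i$ be the flow out of the intact subtrees of $c_i$, including the matched link if $i=0$. After a small total adjustment the $\zeta_i$ are nonnegative and sum to 1. Let $N_i$ be the matching of the cycle that misses $c_i$. Give each cycle edge the value $x(e)=\sum\{\zeta_i:e\in N_i\}$. Now the values at each child sum to 1.

Consider an old inner node or a child that is not inner in the final labelling. By \eqref{FinalEqn} all its carrying edges lie inside one blossom. Remove them. Split the tree of $R$. The flow remaining at the roots of these pieces is small, so delete their root links. Merge the network vertices of each blossom. For each cycle edge from an outer node to an inner node, create a matched link or entry link with flow $x(e)$. The inner children get at most small excess.

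It remains to consider a new outer node $B$, made of $|B|$ nodes of $F$. Let $t$ be the total excess of its old outer nodes, $x_{\rm in}$ the total value of the $F$-edges inside $B$, and $x_{\rm out}$ the flow on the links of $B$. Sum the values at the nodes of $B$. By \eqref{DegEqn}, up to a small error
\[
2x_{\rm in}+x_{\rm out}\ge|B|-t.
\]
We claim $x_{\rm in}\le(|B|-1)/2$ up to a small error. View $R$ as one node again, and take the carrying and matched edges inside $B$. They form a bipartite graph. After a small adjustment the values are nonnegative, every degree is at most 1, and $c_i$ receives at most $\zeta_i$. Add pendant edges so that $c_i$ receives exactly $\zeta_i$. This vector is a convex combination of matchings that cover $R$. Extend each by the appropriate $N_i$. The combination then equals $x$ on the cycle, and each matching has at most $(|B|-1)/2$ edges in $B$. The claim follows.

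So the excess $1-x_{\rm out}$ of $B$ is at most $t$ plus a small amount. There are at most two blossoms, and the errors of the other children sum to a small amount. Finally, pooling masses and excesses does not raise the energy, by convexity of the vertex terms.
\end{proof}

\subsection{Analysis}
\label{AnalysisSec}

We first analyze the phase up to time $T$. Let $P$ be the number of Pay and Grow steps, and $X$ the total number of children in Expand steps.

\begin{lemma}
\label{CountLemma}
$P$, $X$ and the total length of the augmenting paths are $\tO(n)$. There are $\tO(m)$ link operations. The total energy released is $\tO(\phi)$.
\end{lemma}

\begin{proof}
An expanded blossom was present initially or was made permanent. A contraction that absorbs $i$ inner nodes creates at most $3i$ children, and it adds a debt of at least $i$. So $X\le2n+3P$.

The mass created is $O(\omega(n+P))$, plus $\omega$ for each restarted free node. By Lemma \ref{RetreatLemma} the second term is an $O(\omega)$ fraction of the total. So Retreat steps add energy $O(H\omega(n+P))$.

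There are at most $\phi$ augmentations. Their paths have $\tO(\phi/\omega)=\tO(n)$ old nodes in all, and at most $X$ children. Scanning vertices, and later giving them new trees, takes $O(m/n)$ link operations per Pay step. Charge each deletion of a link to its creation. Then there are $O(Pm/n+X)+\tO(\phi/\omega)$ link operations. They add energy $O(\omega(n+P))+\tO(\phi)$.

The initial energy is at most $H\phi$. Augmentations in Expand steps add $O(H\phi)$. Resetting modes at multiples of $Q$ adds $\tO(m\mu T/Q)=\tO(\phi T/Q^2)=\tO(\phi)$. The energy is never below $-\tO(\phi)$. So Lemma \ref{PayLemma} gives
\[
\Omega(H^2\omega P)\le\tO(\phi)+O(H\omega(n+P)).
\]
Since $H$ is large, $P=\tO(\phi/\omega)=\tO(n)$. The other bounds follow.
\end{proof}

\paragraph{Correctness}
Consider an edge between different nodes while time advances. If it has an entry link it satisfies \eqref{ViolEqn}. If it is watched its slack is at least 1. If it is matched it stays tight. Otherwise any outer node containing one of its ends is incomplete, so its slack decreases negligibly. Expand steps keep the blossom duals nonnegative.

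Give a vertex a mark each time it becomes scanned or ceases to be scanned. Also mark both ends of an edge each time it lies on an augmenting path, becomes a cycle edge, or is a cycle edge of an expanded node. By Lemma \ref{CountLemma} there are $\tO(n)$ marks.

An Insert adds at most $7H$ to the violation of its edge, and violations are the only reason a weight is raised. Making an edge tight lowers its weight by at most $7H$. Each of these events marks an end of the edge. So these weight changes are bounded by a function $\pi$ that is $O(H)$ per mark. The bound $\pi(V)=\tO(n)$ does not depend on $c$, and we fix $c$ so that $\pi(V)\le\eps\Gamma$. By Lemma \ref{ProgressLemma} the continuous changes on matched edges total $O(\eps\phi T)=O(\eps\Gamma)$. Charge each to an end of its edge. Thus the perturbation costs $O(\eps\Gamma)$.

While more than $\phi/2$ nodes are free, $y(\Omega)-Y(x)$ grows at rate at least $\phi/2-O(\eps\phi)-2\ge\phi/4$. If we end the phase at time $\tau\le T$, then
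\[
0\le{\rm gap}(N)\le(1+\eps)\Gamma-\tau\phi/4.
\]
So the phase does end before time $T$, and the gap satisfies $(*)$.

\paragraph{Time bound}
By Lemmas \ref{SolveLemma} and \ref{CountLemma}, releasing energy takes time $\hO(\phi/\mu)=\hO(mQ)$. This also bounds the reports. The periodic inspections take time $\hO(mT/Q)=\hO(mQ)$. Every other inspection is charged to a change or report. The dual of an inner node, and the slack of a missing root link, are tracked in the same way as a fast link.

Each augmentation takes time $\hO(m/\phi+k)$. The search for a blossom is paid for by the links that are removed. A blossom keeps the network vertex of its most massive outer node, so a link is moved to another vertex $O(\log\nu)$ times. All this totals $\hO(m)$.

It remains to track the watched edges. An outer node has rate $\Theta(e^{h^*-H})$, where $h^*=\min\{h,H-1\}$. Schedule the next query of an edge from its slack and these rates. Whenever $h^*$ has risen by 1 over its minimum since the node was last rescheduled, reschedule all its edges. Each other query finds that the distance to the threshold, or the rate, has dropped by a constant factor. So there are $O(\log\nu)$ queries per rescheduling.

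Rescheduling $b$ costs $\hO(m/\phi)\cdot\omega(b)$. So we must bound the total increase of $h^*$, weighted by mass. A step of Theorem \ref{CycleThm} contributes at most $\mu$, and a link operation contributes $\tO(\lambda)$. At a contraction, pool the nodes one at a time into the most massive one. Adding a node $b$ with its excess up to $H\omega(b)$ contributes $O(H\omega(b))$, which totals $\tO(n\omega)$. Adding the rest of its excess releases at least as much energy as it contributes. So watched edges take time $\hO(mQ)$.

Since $Q=\tO(\sqrt{n/\phi})$, this proves $(*)$. Randomness affects only the running time. Lemma \ref{ScaleLemma} now gives our result.

\begin{theorem}
\label{MainThm}
In a general graph with integer weights of magnitude at most $W$, a maximum weight matching, or a minimum weight perfect matching, can be found by a Las Vegas algorithm in expected time $n^{1/3+o(1)}m\log W$.
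\end{theorem}

\begin{corollary}
A maximum weight $f$-matching, or $f$-factor, of a multigraph can be found in expected time $m^{4/3+o(1)}\log W$.
\end{corollary}

\begin{proof}
We use Tutte's reduction with routing networks in place of complete bipartite graphs, as in \cite{OAI}. Assume $f(v)\le d(v)$. For each $v$ take an acyclic network of size $\tO(d(v))$, with $d(v)$ inputs and $f(v)$ outputs, in which any $f(v)$ inputs have vertex-disjoint paths to the outputs. A Bene\v s network with the extra outputs deleted will do. Replace each network vertex $z$ by an edge $z^-z^+$, and each arc $zu$ by an edge $z^+u^-$.

Replace each given edge $e$ by two adjacent ports. Join each port to $z^-$ for its own input $z$, with weight $w(e)$. For each output $z$ join $z^+$ to a new vertex. For $f$-matching, these new vertices may stay unmatched. All other weights are 0.

A perfect matching routes a set of edges to distinct outputs at both ends. The sets that occur are exactly the $f$-matchings (or $f$-factors), with weights doubled. The graph has size $\tO(m)$, so Theorem \ref{MainThm} applies.
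\end{proof}

A minimum weight $T$-join is an $f$-factor problem, with loops absorbing even amounts of degree. So the same bound holds for $T$-joins. It therefore holds for the Chinese postman problem, for a shortest $st$-path in an undirected graph with no negative cycle, and for maximum cut in planar graphs \cite{Had}.

\appendix
\section{Maintaining a Fit}
\label{FitSec}

We prove Lemma \ref{FitLemma}. We compute a fit from scratch now and then. In between we correct it recursively on a few terminals and interpolate to the other vertices. The interpolation is a Whitney-type extension, as in Lee and Naor \cite{LN}. Similar weights on neighborhood covers appear in the routing scheme of \cite{RGHZL}.

\paragraph{Rebuilding}
Let $s$ bound the size of the graph, and let $K$ be a parameter. We rebuild at the end of a batch if there have been more than $s/K$ updates since the last rebuild. If $s\le K$ we always rebuild, and there is no recursion.

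A rebuild first computes a 1-fit $p_0$. This is a system of difference constraints, solvable in almost linear time \cite{BCK}. Subtract the differences of $p_0$ from the values of all edges, present and future. The present edges, called {\em old}, now have $|g|\le\ell$. So we need a function that fits the new edges and is Lipschitz on the surviving old edges. The promised fit, minus $p_0$, does this with Lipschitz constant 2.

Reduce the old graph to degree 3 by replacing each vertex with a balanced binary tree, whose edges have the minimum length. This costs a factor $O(\log\nu)$ in the fit. Let $G_0$ be the resulting graph, and $G^-$ its surviving part.

Choose $\tO(s/K)$ terminals greedily so that each vertex has a terminal among its $K$ nearest vertices, unless its component has fewer than $K$ vertices. Add $o$. Later, add both ends of each inserted or deleted edge. Let $\rho(v)$ be the distance in $G_0$ from $v$ to its nearest terminal. This terminal changes at most $K$ times. A path from $v$ of length at most $\rho(v)$ contains no deleted edge.

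For each power $2^i$ build a sparse neighborhood cover of $G_0$ \cite{ABCP}. For some $\beta=O(\log\nu)$, each ball of radius $2^i$ lies in a cluster, each cluster lies within distance $\beta2^i$ of its center, and each vertex is in at most $\beta$ clusters. Give $v$ the weight $\min\{1,2^{-i}{\rm dist}(v,V-C)\}$ in cluster $C$, and normalize these weights to sum to 1. Across an edge of length $\ell$, the resulting distribution changes by $O(\beta\ell/2^i)$ in $L_1$ norm.

\paragraph{Recursion}
Apply Theorem \ref{SparseThm} to $G^-$ and the terminals. The next level consists of the new edges and the sparsifier, whose edges get value 0 and doubled lengths. It has a 1-fit, since a 2-Lipschitz function on the terminals extends to one on the whole sparsifier. The recursion supplies a $\kappa'$-fit $q$. On the terminals, $q$ has Lipschitz constant $\Lambda=2\gamma\kappa'$ for distances in $G^-$.

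(We choose $p_0$ within the known bound on the promised fit. That bound then doubles per level, and we may cap lengths at twice the bound. So all numbers stay polynomial.)

\paragraph{Interpolation}
A terminal keeps its value $q$. A vertex with $\rho=\infty$ gets 0. A cluster gets the value of the terminal nearest its center. For any other vertex $v$, write $\rho(v)/(8\beta)$ as a convex combination of two consecutive powers of 2. Mix the distributions of $v$ for these two powers in the same proportions, and give $v$ the resulting average of cluster values.

The centers used by $v$ are within distance $\rho(v)/4$. So the terminals used by $v$ are within distance $2\rho(v)$ in $G^-$. Consider a surviving edge $uv$ of length $\ell$, with $\rho(u)\le\rho(v)$. If $\ell\ge\rho(v)/2$, all terminals used by $u$ or $v$ are within $O(\ell)$ of each other, and the two values differ by $O(\Lambda\ell)$. Otherwise the two distributions differ by $O(\beta^2\ell/\rho(v))$, and the terminals are within $O(\rho(v))$ of each other. Then the values differ by $O(\beta^2\Lambda\ell)$.

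Adding $p_0$ gives a fit with factor $\tO(\gamma)\kappa'$.

\paragraph{Time bound}
A value is a constant plus a linear combination of $O(\beta)$ values of the next level. Whenever the definition of a vertex's or cluster's value changes, store the time, its integral, and the integrals of the terms of its new definition. With $d$ levels a query then takes time $O(\beta)^d$.

Between rebuilds a level makes $\tO(sK)$ such changes. So it spends amortized time $\hO(K^2)\,O(\beta)^d$ per update. It passes $O(\gamma)$ amortized updates to the next level, which has size $\tO(\gamma s/K)$.

Let $d\to\infty$ slowly enough that $(\gamma\,{\rm polylog}\,\nu)^d=\nu^{o(1)}$. Take $K=\gamma\,\nu^{\Theta(1/d)}$, so that $d$ levels suffice. Then the factor of the fit and the time per operation are both $\nu^{o(1)}$. \hfill$\Box$

\end{document}
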